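\documentclass[a4paper]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}

\newcommand{\bA}{\mathbb A}
\newcommand{\bP}{\mathbb P}
\newcommand{\sA}{\mathscr A}
\newcommand{\sB}{\mathscr B}
\newcommand{\sC}{\mathscr C}
\newcommand{\sE}{\mathscr E}
\newcommand{\sF}{\mathscr F}
\newcommand{\sG}{\mathscr G}
\newcommand{\sH}{\mathscr H}
\newcommand{\sK}{\mathscr K}
\newcommand{\sL}{\mathscr L}
\newcommand{\sN}{\mathscr N}
\newcommand{\sO}{\mathscr O}
\newcommand{\sQ}{\mathscr Q}
\newcommand{\sS}{\mathscr S}
\newcommand{\sV}{\mathscr V}
\newcommand{\sW}{\mathscr W}
\newcommand{\fp}{\mathfrak p}
\newcommand{\Kp}{K^{\mathrm{perf}}}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}

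\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{notation}[thm]{Notation}
\newtheorem{construction}[thm]{Construction}
\numberwithin{equation}{section}

\title{Rationally connected fibrations in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a normal projective variety over a perfect field of characteristic $p>0$. Let $D$ be a reduced divisor, possibly zero, such that $K_X+D$ is not pseudo-effective. We show that $X$ has a rational fibration of positive relative dimension such that any finite number of general points of the geometric generic fibre lie on the image of a single affine line which stays in the fibre and avoids $D$.

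In particular, the fibres are rationally connected, and not merely chain connected. Every variety is therefore birational to a tower of rationally connected fibrations over a base with pseudo-effective canonical class. The proof uses neither free curves, nor resolution of singularities, nor the minimal model program.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

\subsection{Introduction}

Let $X$ be a normal projective variety whose canonical class is not pseudo-effective. One expects that $X$ is covered by rational curves, and that these curves are organised in a fibration. Over the complex numbers this is well known. It follows from the duality theorem of \cite{BDPP}, from bend-and-break \cite{MM86}, and from the existence of the rational quotient \cite{Cam92,KMM92}.

\begin{thm}\label{thm:class}
If $X$ is a complex projective manifold and $K_X$ is not pseudo-effective, then there is a dominant rational map $X\dashrightarrow Y$ whose general fibre is rationally connected and of positive dimension.
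\end{thm}

In positive characteristic only part of the argument survives. A smooth $X$ is still uniruled \cite{MM86,FL17}, and there is still a quotient whose fibres are connected by \emph{chains} of rational curves \cite[IV.5]{Kol96}. Chain connectedness is a weak property, shared by the cone over any projective variety. To replace a chain by an irreducible curve one has to deform it, and the usual argument requires free curves. These need not exist: Waldron and Witaszek \cite{WW26} have found a smooth Fano fourfold that has none.

Obstructions can often be avoided by deforming along a subsheaf of the tangent sheaf. Kebekus, Kousidis and Lohmann \cite{KKL} do this for any involutive subsheaf on a complex manifold. Their theorem includes two deformation theories designed to produce rational curves, Miyaoka's for foliations \cite{Miy87} and Keel--McKernan's for logarithmic pairs \cite{KM99}. Its proof integrates vector fields. In characteristic $p$, however, a foliation can be integrated only to order $p-1$, and the positive part of the tangent sheaf may become visible only after a Frobenius pull-back.

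We show that both defects disappear on a suitable, usually infinite, purely inseparable cover of $X$. This gives Theorem~\ref{thm:class} in characteristic $p$, in every dimension, for all normal varieties, and in logarithmic form.

\subsection{Main result}

Throughout, $k$ is a perfect field of characteristic $p>0$, and varieties are geometrically integral. The statement requires two definitions.

\begin{defn}\label{def:alpha}
A \emph{degree function} on a normal projective variety $X$ is a homomorphism $\alpha:\Cl(X)\to\mathbb R$ which is non-negative on effective divisors. A Weil divisor is \emph{pseudo-effective} if every degree function is non-negative on it.
\end{defn}

If the numerical class of a divisor lies outside the closed cone of effective classes, then a linear form separates it from this cone. The results below therefore hold with the numerical notion of pseudo-effectivity as well.

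\begin{defn}
A variety $V$ over an algebraically closed field is \emph{multiply $\bA^1$-connected} if for every $\ell$ there are a variety $P$ and a morphism $P\times\bA^1\to V$ such that the evaluation map $P\times(\bA^1)^\ell\to V^\ell$ is dominant.
\end{defn}

If $V$ is proper, the case $\ell=2$ is the definition of rational connectedness.

\begin{notation}
The \emph{geometric generic fibre} of a dominant rational map $X\dashrightarrow Y$ is the closure in $X_{\overline{k(Y)}}$ of the fibre over the geometric generic point of $Y$. We always give it the reduced structure.
\end{notation}

\begin{thm}[Existence of $\bA^1$-connected fibrations]\label{thm:main}
Let $X$ be a normal projective variety over $k$, let $U\subseteq X$ be a dense open set, and let $D$ be the sum of the prime divisors contained in $X\setminus U$.

If $K_X+D$ is not pseudo-effective, then there is a dominant rational map $X\dashrightarrow Y$ over $k$, with $\dim Y<\dim X$, whose geometric generic fibre $Z$ is irreducible and has the property that $Z\cap U$ is multiply $\bA^1$-connected.
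\end{thm}

Removing a set of codimension two from $U$ does not change the hypothesis. The affine lines can thus be required to avoid the singular locus of $X$. The case $U=X$ gives the following structure theorem.

\begin{cor}[Towers of rationally connected fibrations]\label{cor:tower}
For every projective variety $X$ over $k$ there are dominant rational maps of projective varieties
$$
X=Y_0\dashrightarrow Y_1\dashrightarrow\cdots\dashrightarrow Y_b,\qquad b\ge0,
$$
with rationally connected geometric generic fibres, such that every normal projective variety birational to $Y_b$, or to a purely inseparable cover of $Y_b$, has pseudo-effective canonical class.
\end{cor}

The next statement extends and refines the theorem of Keel and McKernan on open surfaces.

\begin{cor}[Open surfaces]\label{cor:surf}
Let $U$ be a smooth surface of logarithmic Kodaira dimension $-\infty$ over $k=\overline k$. Then either $U$ is multiply $\bA^1$-connected, or $U$ has a rational map onto a curve whose geometric generic fibre is dominated by $\bA^1$.
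\end{cor}

The proof also gives a condition under which $Y$ is a point.

\begin{cor}[Positive tangent sheaves]\label{cor:pos}
Let $X$, $U$ and $D$ be as in Theorem~\ref{thm:main}. If some degree function is negative on the determinant of every non-zero subsheaf of $\Omega^{[1]}_X(\log D)$, then $U_{\overline k}$ is multiply $\bA^1$-connected.
\end{cor}

\begin{rem}
We compare these statements with earlier work and list the ideas that we borrow.
\begin{enumerate}
\item \emph{Foliations.} In characteristic zero, positive foliations have algebraic and rationally connected leaves \cite{Bos01,BM16,KST07,CP19}. The counting argument of Section~\ref{sec:leaves} is taken from this circle of ideas. Quotients by foliations in characteristic $p$ were studied by Ekedahl \cite{Eke87} and used by Miyaoka \cite{Miy87}. Shen \cite{She10} iterated them, assuming that two general points lie on a free rational curve. Infinite towers of foliations are studied in \cite{Gra}. The use of the canonical connection in Lemma~\ref{lem:step} follows \cite{MR83} and \cite[Sect.~3.2]{JLR26}.

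\item \emph{Logarithmic pairs.} Over $\mathbb C$, Chen and Tseng \cite{CT26} have proved the logarithmic bend-and-break conjecture of \cite{KM99}, and Xu \cite{Xu26} has shown that the smooth locus of a klt Fano variety is rationally connected.

\item \emph{Positive characteristic.} The minimal model program provides Mori fibre spaces in low dimensions, see \cite{Tan14,BW17}. Jovinelly, Lehmann and Riedl construct free curves of higher genus from a positive tangent sheaf \cite{JLR25}, and deduce that globally $F$-regular varieties are rationally chain connected \cite{JLR26}. Corollary~\ref{cor:pos} produces irreducible rational curves from such positivity. Theorem~\ref{thm:main} needs only the canonical class.

\item \emph{Jets.} Weighted jets gain a harmonic sum in positivity, as in \cite{Dem11}. The idea of using this gain to turn jets into polynomial curves is taken from \cite{CT26}, where it is credited to a recent new proof of the Miyaoka--Mori criterion, cited there as [GX]. That method produces a curve. To control the whole family of curves so obtained, we combine it with a monomial degeneration in the spirit of \cite{CH88}.
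\end{enumerate}
\end{rem}

\begin{rem}
By \cite{WW26}, the curves in Theorem~\ref{thm:main} cannot in general be chosen free. We do not prove that the fibres of the composite map $X\dashrightarrow Y_b$ in Corollary~\ref{cor:tower} are rationally connected.
\end{rem}

\subsection{Outline of the paper}

Section~\ref{sec:jets} discusses slopes on purely inseparable covers and proves an inequality for cones of jets. Section~\ref{sec:strategy} explains how this inequality produces rational curves, and what is missing in the general case. The missing object, which we call a positive field, is constructed in Section~\ref{sec:positive}. In Section~\ref{sec:leaves} we show that it has algebraic leaves. Section~\ref{sec:proof} contains the proofs of Theorem~\ref{thm:main} and of its corollaries.

\section{Slopes and jet bundles}\label{sec:jets}

From now on we fix $X$, $U$ and $D$ as in Theorem~\ref{thm:main}, and a degree function $\alpha$. We write $n=\dim X$ and $K=k(X)$. The perfect closure of $K$ is $\Kp$, and $\Fr$ denotes the absolute Frobenius morphism.

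\subsection{Slopes on purely inseparable covers}

\begin{notation}
A \emph{level} is a finite extension $M$ of $K$ inside $\Kp$. We write $X_M$ for the normalisation of $X$ in $M$, and $D_M$ for the reduced preimage of $D$. An open set is \emph{big} if its complement has codimension at least two. A \emph{bundle} is a locally free sheaf on a big open subset of some $X_M$. We freely shrink this subset and pull bundles back to higher levels.
\end{notation}

The map $X_M\to X$ is a finite homeomorphism. Every Weil divisor on $X_M$ is therefore the pull-back of a unique $\mathbb Q$-divisor on $X$, and $\alpha$ extends to a degree function on $X_M$. We put $\deg\sF=\alpha(c_1(\sF))$ for a coherent sheaf $\sF$ on a smooth big open set. The degree is additive, and it is non-negative on torsion sheaves. The degree of a bundle does not change under pull-back to a higher level, and $\Fr^*$ multiplies it by $p$.

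Let $\sF$ be a bundle. Every $\Kp$-subspace of its generic fibre defines a subbundle at some level, and hence has a degree. \emph{Slopes $\mu=\deg/\rank$, the numbers $\mu_{\max}$ and $\mu_{\min}$, and semistability will always refer to all these subspaces.} Our semistability is thus what is usually called strong semistability, and $\Fr^*$ multiplies $\mu_{\max}$ and $\mu_{\min}$ by $p$. The degrees of subspaces are bounded above, because $\sF$ embeds into a sum of line bundles. They satisfy
\begin{equation}\label{eq:super}
\deg 0=0,\qquad \deg(A+B)+\deg(A\cap B)\ge\deg A+\deg B.
\end{equation}

\begin{fact}\label{fact:HN}
Suppose that a real function on the subspaces of a finite-dimensional vector space is bounded above and satisfies \eqref{eq:super}. Then the space has a Harder--Narasimhan filtration.
\end{fact}

\begin{proof}
Let $\mu$ be the supremum of the slopes, and let $\rho$ be the largest dimension in which slopes come arbitrarily close to $\mu$. If $A\ne B$ have dimension $\rho$ and slopes greater than $\mu-\varepsilon$, then \eqref{eq:super} gives $\mu(A+B)>\mu-2\varepsilon$. For small $\varepsilon$ this contradicts the choice of $\rho$. Hence there is a subspace of dimension $\rho$ and slope $\mu$. Divide by it and use induction.
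\end{proof}

\begin{fact}[Ramanan--Ramanathan]\label{fact:RR}
Tensor products of semistable bundles are semistable.
\end{fact}

\begin{proof}
This is \cite[Thm.~3.23]{RR84}, stated there for polarised manifolds. We recall the argument, to show that it applies to any degree function. Exterior powers embed into tensor powers. It therefore suffices to show that a line subbundle $\sL$ in a tensor product of semistable bundles $\sF_i$, of ranks $r_i$, has degree at most $\sum\mu(\sF_i)$.

Let $v$ span the generic fibre of $\sL$. If $v$ is unstable for $\prod\mathrm{SL}(r_i)$, Kempf's optimal one-parameter subgroup can be chosen over the perfect field $\Kp$ \cite[Thm.~4.2]{Kem78}. It defines decreasing filtrations of the $\sF_i$, with weights $w$ such that $\sum_w w\rank\gr_w\sF_i=0$. If $v$ is semistable, take the trivial filtrations. By \cite[Prop.~1.12]{RR84}, after rescaling the weights by a positive rational number, there is a semi-invariant of some degree $d>0$ for $\prod\mathrm{GL}(\gr_w\sF_i)$, with character $\prod\det(\gr_w\sF_i)^{d/r_i+dw}$, which does not vanish on the leading term of $v$. It can be chosen over $\mathbb F_p$, and then it gives a non-zero map from $\sL^d$ to the corresponding line bundle. Thus
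$$
\deg\sL\le\sum_i\mu(\sF_i)+\sum_{i,w}w\deg\gr_w\sF_i .
$$
The last sum is non-positive by semistability.
\end{proof}

Symmetric and exterior powers of a semistable bundle are quotients of tensor powers of the same slope, and so they are semistable. Using Harder--Narasimhan filtrations, we find that $\mu_{\max}$ and $\mu_{\min}$ are additive under tensor products, and that $\mu_{\max}(\Sym^\nu\sF)$ and $\mu_{\max}(\bigwedge^\nu\sF)$ are at most $\nu\,\mu_{\max}(\sF)$.

\subsection{Jet bundles}\label{ssec:jets}

Let $M$ be a level and $S\subseteq X_M$ a smooth big open set. Let $W\to S$ be a smooth morphism with a section, and let $\sC$ be the conormal bundle of the section. Assume that we are given a filtration $0=\sC_0\subset\sC_1\subset\cdots\subset\sC$ by subbundles with semistable quotients. No condition is imposed on the order of their slopes.

A system of formal coordinates $(t_i)$ along the section is \emph{adapted} if every $\sC_b$ is spanned by some of the $dt_i$. Each index $i$ then belongs to one \emph{block} $b$, and we put
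$$
\sigma_i=-\mu(\sC_b/\sC_{b-1}).
$$
Adapted coordinates exist locally on $S$. We fix such a system at the generic point.

\begin{construction}
Fix a number $m$. A \emph{based $m$-jet} is a map from the $m$th order neighbourhood of $0\in\bA^1$ to a fibre of $W\to S$ which takes $0$ to the section. In coordinates it is given by
$$
t_i=\sum_{j=1}^m t_{ij}z^j \pmod{z^{m+1}}.
$$
The functions on the bundle of based $m$-jets form a graded $\sO_S$-algebra $\sA=\bigoplus\sA_w$ with locally free summands. Its generic fibre is the polynomial ring $A=M[t_{ij}]$, where $t_{ij}$ has weight $j$.

If $\sN$ is a line bundle on $S$ and $y$ is a section of its pull-back to $W$, then the coefficient of $z^j$ in $y$ is a map $y^{(j)}:\sN^{-1}\to\sA_j$.
\end{construction}

The \emph{type} of a monomial in the $t_{ij}$ is the tuple $(a_{bj})$, where $a_{bj}$ is its degree in the variables of block $b$ and weight $j$. We order the types first by $-\sum a_{bj}$, then by $\sum b\,a_{bj}$, and then lexicographically.

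Under a change of adapted coordinates, $t_{ij}$ is replaced by a linear form in variables of weight $j$ from the same or lower blocks, plus monomials of weight $j$ and degree at least two. The order therefore defines a filtration of $\sA_w$ by subbundles which is independent of the coordinates. Its graded pieces are
\begin{equation}\label{eq:pieces}
\bigotimes_{b,j}\Sym^{a_{bj}}(\sC_b/\sC_{b-1}).
\end{equation}
For a monomial $\mathbf t=\prod t_{ij}^{c_{ij}}$, put $\sigma(\mathbf t)=\sum c_{ij}\sigma_i$. By Fact~\ref{fact:RR}, the piece that contains $\mathbf t$ is semistable of slope $-\sigma(\mathbf t)$.

\subsection{Cones of jets}

The next result says that equations of small degree on $S$ cannot constrain many jet coordinates of low weight in the positive directions.

\begin{prop}\label{prop:cone}
Let $P_\lambda:\sN_\lambda^{-1}\to\sA_{j_\lambda}$ be finitely many maps, where $j_\lambda\ge1$ and the $\sN_\lambda$ are line bundles of non-negative degree. View the $P_\lambda$ as elements of $A$, and let $\Sigma_0$ be a set of variables $t_{ij}$ that occur in none of them.

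Then there are a homogeneous prime ideal $\fp\subset A$ containing all $P_\lambda$, and a set of variables $\Sigma\supseteq\Sigma_0$ which is algebraically independent in $A/\fp$ over $M$, such that
$$
\sum_{t_{ij}\notin\Sigma}\frac{\sigma_i}{j}\ \le\ \sum_\lambda\frac{\deg\sN_\lambda}{j_\lambda}.
$$
\end{prop}

\begin{proof}
Let $A'\subseteq A$ be the polynomial ring in the variables outside $\Sigma_0$. All prime ideals in this proof are homogeneous and extended from $A'$. For a graded $\sA$-module $\sB$ and $0<u<1$, put
$$
H_\sB(u)=\sum_w(\rank\sB_w)u^w,\qquad \Theta_\sB(u)=-\sum_w(\deg\sB_w)u^w.
$$
For a prime $\fp$, let $\sB$ be the torsion-free quotient of $\sA$ with generic fibre $A/\fp$, and set
$$
T(\fp)=\limsup_{u\to1}\,(1-u)\frac{\Theta_\sB(u)}{H_\sB(u)}.
$$
By \eqref{eq:standard} below, the coefficients of $\Theta_\sB$ are bounded above by a polynomial in $w$. Hence $\Theta_\sB(u)$ and $T(\fp)$ are defined, possibly with value $-\infty$.

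\smallskip
\emph{An upper bound.} Refine the order of types to a multiplicative total order on monomials. Call a monomial \emph{standard} if it is not the largest monomial of a homogeneous element of $\fp$. The kernel of $\sA_w\to\sB_w$ inherits a filtration whose graded pieces are subsheaves of the semistable bundles \eqref{eq:pieces}. Their ranks are the numbers of non-standard monomials of each type. This bounds the degree of the kernel from above and gives
\begin{equation}\label{eq:standard}
-\deg\sB_w\le\sum_{\mathbf t\text{ standard of weight }w}\sigma(\mathbf t),
\end{equation}
with equality for $\fp=0$.

The non-standard monomials span a monomial ideal which is extended from $A'$. The standard monomials therefore form a finite disjoint union of sets
$$
\mathbf t_0\cdot\{\text{all monomials in the variables }\Sigma\},\qquad\text{with }\Sigma\supseteq\Sigma_0.
$$
Divisors of standard monomials are standard, so each such $\Sigma$ is algebraically independent modulo $\fp$. On such a set, the average of $\sigma(\mathbf t)$, where $\mathbf t$ is given the mass $u^{\operatorname{weight}(\mathbf t)}$, equals
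$$
\sigma(\mathbf t_0)+\sum_{t_{ij}\in\Sigma}\frac{\sigma_iu^j}{1-u^j}.
$$
Multiply by $1-u$ and let $u\to1$. For one of the sets $\Sigma$ we obtain
\begin{equation}\label{eq:upper}
T(\fp)\le\sum_{t_{ij}\in\Sigma}\frac{\sigma_i}{j},
\qquad\text{whereas}\qquad
T(0)=\sum_{\text{all }t_{ij}}\frac{\sigma_i}{j}.
\end{equation}

\emph{Imposing one equation.} Assume that $T(\fp)$ is finite, so that $\Theta_\sB$ converges on $(0,1)$. Let $P:\sN^{-1}\to\sA_j$ be one of the given maps, with $P\notin\fp$. We claim that there is a prime $\fp'\supseteq(\fp,P)$ with
\begin{equation}\label{eq:cut}
T(\fp')\ge T(\fp)-\frac{\deg\sN}{j}.
\end{equation}
Multiplication by $P$ gives exact sequences
$$
0\to\sB_{w-j}\otimes\sN^{-1}\to\sB_w\to\sQ_w\to0.
$$
Thus $H_\sQ=(1-u^j)H_\sB$ and $\Theta_\sQ=(1-u^j)\Theta_\sB-(\deg\sN)u^jH_\sB$. It follows that the right hand side of \eqref{eq:cut} equals $\limsup\,(1-u)\Theta_\sQ/H_\sQ$.

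The module $A/(\fp,P)$ has a finite graded filtration with quotients $(A/\fp_\nu)(-w_\nu)$, where the primes $\fp_\nu$ contain $(\fp,P)$. We choose the filtration over $A'$ and extend it to $A$. It induces a filtration of $\sQ/\text{torsion}$ with torsion-free quotients $\sQ^\nu$. Let $\sB^\nu$ be the algebra attached to $\fp_\nu$. For a suitable effective divisor $G_\nu$, the generator of the $\nu$th quotient gives a map $\sO_S(-G_\nu)\to\sQ^\nu_{w_\nu}$. This yields injections $\sB^\nu_{w-w_\nu}(-G_\nu)\to\sQ^\nu_w$ with torsion cokernel. Torsion sheaves have non-negative degree, and so
$$
H_\sQ=\sum_\nu u^{w_\nu}H_{\sB^\nu},\qquad
\Theta_\sQ\le\sum_\nu u^{w_\nu}\bigl(\Theta_{\sB^\nu}+\alpha(G_\nu)H_{\sB^\nu}\bigr).
$$
Consequently $\limsup\,(1-u)\Theta_\sQ/H_\sQ\le\max_\nu T(\fp_\nu)$, which proves \eqref{eq:cut}.

\smallskip
To conclude, start with $\fp=0$ and apply \eqref{eq:cut} to the $P_\lambda$ in turn, skipping those that already lie in the current prime. Then apply \eqref{eq:upper} to the last prime.
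\end{proof}

\section{Strategy for the proof of Theorem~\ref*{thm:main}}\label{sec:strategy}

\subsection{The case of a positive tangent sheaf}

Suppose first that $U=X\subseteq\bP^N$ and that $\mu_{\min}(T_X)>0$. Apply Section~\ref{sec:jets} to the first projection $X\times X\to X$ and to the diagonal, after lifting the second factor to the affine cone. Let $\Delta$ bound the degrees of the equations of $X$, and take jets of order $m=\Delta e$.

We impose the condition that the coefficients of $z^j$ in the homogeneous coordinates vanish for $e<j\le m$. A jet with this property is a polynomial of degree at most $e$ which satisfies the equations of $X$ to order $\Delta e$, and therefore exactly. It is a rational curve.

The right hand side in Proposition~\ref{prop:cone} is a fixed multiple of $\sum_{e<j\le\Delta e}1/j\le\log\Delta$. It stays bounded as $e$ grows. If our curves failed to pass through $\ell$ general points, a positive proportion of the jet coordinates would be missing from $\Sigma$. The left hand side would then grow like $\log e$.

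\subsection{The general case}

If $T_X$ has quotients of negative degree, the argument fails, since omitting a variable with $\sigma_i<0$ decreases the left hand side. We would like to use only jets along the positive part of $T_X$. This requires leaves of arbitrarily high order.

Now $p^a$th powers are constant on jets of order less than $p^a$. A direction can thus be removed from the problem by extracting $p$th roots of its coordinates again and again. If the differentials of these coordinates span a bundle of non-negative degree, extracting roots does not increase the degree of the canonical class. We therefore pass to a maximal field $L\subseteq\Kp$ on which this degree has not increased. Maximality forces all remaining directions to be positive, and the negativity of $K_X+D$ ensures that some direction remains. The maximal perfect subfield of $L$ will turn out to be the perfect closure of the function field of $Y$.

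\section{Purely inseparable covers and positive fields}\label{sec:positive}

\subsection{The canonical class of a cover}

For a level $M$, let $\sE_M$ be the bundle $\Omega^1_{X_M}(\log D_M)$, defined where $X_M$ and $D_M$ are smooth. Put
$$
\kappa(M)=\deg\sE_M=\alpha(K_{X_M}+D_M).
$$
An inclusion $M\subseteq M'$ induces a map $\sE_M\to\sE_{M'}$.

\begin{lem}\label{lem:kappa}
Let $M$ be a level.
\begin{enumerate}
\item If $f_1,\dots,f_c\in M$ have linearly independent differentials, spanning the subbundle $\sF\subseteq\sE_M$, then
$$
\kappa\bigl(M(f_1^{1/p},\dots,f_c^{1/p})\bigr)=\kappa(M)-\bigl(1-\tfrac1p\bigr)\deg\sF.
$$
\item If $N$ is a level with $M^p\subseteq N\subseteq M$, and $\sF\subseteq\sE_M$ is the subbundle spanned by $dN$, then
$$
(p-1)\deg\sF=p\,\kappa(M)-\kappa(N).
$$
\end{enumerate}
\end{lem}

\begin{proof}
Let $\sK\subseteq T_{X_M}$ be the $p$-closed foliation that annihilates the $df_i$. Let $\pi:X_M\to X'$ be the quotient, whose function field is $M^p(f_1,\dots,f_c)$. By \cite[Cor.~3.4]{Eke87},
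$$
\pi^*K_{X'}\sim K_{X_M}-(p-1)c_1(\sK).
$$
Let $E$ be a component of $D_M$, with image $E'$. If $\sK$ is tangent to $E$, then the ideal of $E$ descends and $\pi^*E'=E$. Otherwise $\pi^*E'=pE$, and $\sK\cap\sE_M^*$ has colength one in $\sK$ along $E$. Since $\sK\cap\sE_M^*=(\sE_M/\sF)^*$, the reduced image $D'$ of $D_M$ satisfies
$$
\pi^*(K_{X'}+D')\sim K_{X_M}+D_M+(p-1)c_1(\sE_M/\sF).
$$
This divisor has degree $p\,\kappa(M)-(p-1)\deg\sF$. Put $M'=M(f_1^{1/p},\dots,f_c^{1/p})$. The map $X_{M'}\to X'$ is a Frobenius morphism, so the same degree equals $p\,\kappa(M')$. This proves (1).

In particular, $\kappa(N^{1/p})=\kappa(N)/p$ for every level $N$. For (2), write $N=M^p(f_1,\dots,f_c)$ with independent $df_i$, and apply (1) to the extension $N^{1/p}$ of $M$.
\end{proof}

\begin{cor}\label{cor:bounded}
The function $\kappa$ is bounded below on the set of all levels.
\end{cor}

\begin{proof}
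Choose $B$ such that all quotients of $\sE_K$, at any level, have degree at least $-B$. Suppose that $\kappa(M)<-B$, and apply Lemma~\ref{lem:kappa}(2) with $N=KM^p$. The bundle $\sF$ is the saturation of a quotient of $\sE_K$, so $\deg\sF\ge-B$. Hence $\kappa(KM^p)<-B$. After finitely many repetitions we reach $\kappa(K)<-B$, which is false.
\end{proof}

\subsection{Infinite covers}\label{ssec:infinite}

Let $L$ be any field with $K\subseteq L\subseteq\Kp$. The levels contained in $L$ form a directed set. Limits over $M$, and the phrase ``for large $M$'', refer to this set.

The space $\Omega^1_{L/k}$ has some dimension $r\le n$, which we call the \emph{rank} of $L$. Fix $x=(x_1,\dots,x_r)$ in $L$ such that the $dx_i$ form a basis. Then $x$ is a $p$-basis: for every power $q$ of $p$, the monomials in $x$ with exponents less than $q$ form a basis of $L$ over $L^q$. Levels are finitely generated over $k$. Therefore,
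\begin{equation}\label{eq:deep}
\text{given $q$ and a level $M_0\subseteq L$, we have $M_0\subseteq M^q(x)$ for large $M$.}
\end{equation}

For a level $M$ with $K(x)\subseteq M\subseteq L$, let $\sG_M\subseteq\sE_M$ be the subbundle spanned by $dx_1,\dots,dx_r$.

\begin{defn}[Positive field]
The field $L$, with its $p$-basis $x$, is \emph{positive} if $r\ge1$ and there is a number $c>0$ such that $\mu_{\max}(\sG_M)\le-c$ for all these levels $M$.
\end{defn}

We identify the generic fibres of all $\sG_M$ over $\Kp$ with $\Omega=\Omega^1_{L/k}\otimes_L\Kp$. A subspace $W\subseteq\Omega$ defines a subbundle $\sW_M\subseteq\sG_M$. For $M\subseteq M'$ the map $\sG_M\to\sG_{M'}$ is generically an isomorphism. Hence $\deg\sW_M$ and $\deg(\sG_M/\sW_M)$ are both non-decreasing in $M$.

Assume that $\deg\sG_M$ is bounded above. Then the limit
$$
\deg_LW=\lim_M\deg\sW_M
$$
exists, and $0\le\deg_LW-\deg\sW_M\le\deg_L\Omega-\deg\sG_M$. The convergence is thus uniform in $W$. In particular, Fact~\ref{fact:HN} applies to $\deg_L$, and the numbers $\mu_{\max}$ and $\mu_{\min}$ of subspaces and quotients converge as well.

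\begin{lem}\label{lem:step}
Assume that $\deg\sG_M$ is bounded above, that $r\ge1$, and that $L$ is not positive. Then there are elements $f_1,\dots,f_c\in L$, with $c\ge1$, whose differentials are independent in $\Omega^1_{L/k}$ and span a subspace with $\deg_L\ge0$.
\end{lem}

\begin{proof}
Since $L$ is not positive, the first slope in the Harder--Narasimhan filtration for $\deg_L$ is non-negative. Let $W\ne0$ be the last step of this filtration with $\mu_{\min}(W)\ge0$. If $W=\Omega$, take $f=x$. Otherwise $\mu_{\max}(\Omega/W)<0$. Writing $\sQ_M=\sG_M/\sW_M$, we have for large $M$
\begin{equation}\label{eq:gap}
\mu_{\max}(\sQ_M)<\min\{0,\ \mu_{\min}(\sW_M)\}.
\end{equation}
After renumbering the $x_i$, the space $W$ has a basis
$$
\omega_i=dx_i+\sum_{j>\dim W}w_{ij}\,dx_j,\qquad i\le\dim W,\quad w_{ij}\in\Kp.
$$
Let $q=p^a$ be the smallest power of $p$ such that all $w_{ij}^q$ lie in $L$. By \eqref{eq:deep}, we can fix a level $M$ which satisfies \eqref{eq:gap} and for which all $w_{ij}^q$ lie in $M^p(x)$. The $d(w_{ij}^q)$ are then rational sections of $\sG_M$.

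\smallskip
\emph{Case $q>1$.} Not all $w_{ij}^q$ lie in $L^p$, so their differentials span a non-zero subspace $W'\subseteq\Omega$. The subbundle $\Fr^{a*}\sW_M\subseteq\Fr^{a*}\sG_M$ is defined at level $M$. Its second fundamental form with respect to the canonical connection is a map
$$
\Fr^{a*}\sW_M\otimes\Fr^{a*}\sQ_M^*\to\Omega^1_{X_M}\subseteq\sE_M.
$$
The sections $\Fr^{a*}dx_j$ are horizontal, so the generic image of this map is spanned by the $d(w_{ij}^q)$. By \eqref{eq:gap} and Fact~\ref{fact:RR}, the source has $\mu_{\min}>0$. Thus $\deg_LW'\ge\deg\sW'_M>0$, and we choose the $f_i$ among the $w_{ij}^q$.

\smallskip
\emph{Case $q=1$.} Now $\sW_M$ is defined at level $M$. Exterior differentiation induces a linear map $\sW_M\to\bigwedge^2(\sE_M/\sW_M)$. Since $d\omega_i=\sum dw_{ij}\wedge dx_j$, its image lies in the subbundle $\bigwedge^2\sQ_M$. The map vanishes by \eqref{eq:gap}. The annihilator $\sW_M^\perp\subseteq\sE_M^*$ is therefore closed under the Lie bracket.

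It follows that $\xi\mapsto\xi^p$ induces a linear map $\Fr^*\sW_M^\perp\to\sW_M^*$. If $\xi$ kills $x_1,\dots,x_r$, then so does $\xi^p$. The map therefore factors through
$$
\Fr^*(\sW_M^\perp/\sG_M^\perp)=\Fr^*\sQ_M^*,
$$
and it vanishes, again by \eqref{eq:gap}. Thus $\sW_M^\perp$ is closed under $p$th powers. By Jacobson's correspondence, $W$ is spanned by differentials of elements of $M$.
\end{proof}

\subsection{Existence of positive fields}

\begin{prop}\label{prop:positive}
If $\alpha(K_X+D)<0$, then there is a positive field.
\end{prop}

\begin{proof}
For $K\subseteq L\subseteq\Kp$, put $\kappa(L)=\liminf_{M\subseteq L}\kappa(M)$. The condition $\kappa(L)\le\kappa(K)$ means that, for every $\varepsilon>0$, every level in $L$ is contained in a level $M\subseteq L$ with $\kappa(M)\le\kappa(K)+\varepsilon$. It holds for $L=K$ and passes to unions of chains. By Zorn's lemma there is a maximal field $L$ with $\kappa(L)\le\kappa(K)$. The number $\kappa(L)$ is negative, and it is finite by Corollary~\ref{cor:bounded}. Choose a $p$-basis $x$ of $L$.

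We first bound $\deg\sG_M$. Given $\varepsilon>0$, choose a level $M_0\subseteq L$ that contains $x$ and such that all levels between $M_0$ and $L$ have $\kappa\ge\kappa(L)-\varepsilon$. There are arbitrarily large $M$ with $\kappa(M)\le\kappa(L)+\varepsilon$ and $M_0\subseteq M^p(x)$. Lemma~\ref{lem:kappa}(2), applied to the level $N=M^p(x)$, gives
$$
\deg\sG_M=\frac{p\,\kappa(M)-\kappa(N)}{p-1}\le\kappa(L)+3\varepsilon.
$$
By monotonicity, $\deg\sG_M\le\kappa(L)<0$ for all $M$. In particular, $r\ge1$.

Suppose that $L$ is not positive, and take $f=(f_1,\dots,f_c)$ from Lemma~\ref{lem:step}. Let $W$ be the span of the $df_i$. The field $L'=L(f^{1/p})$ is strictly larger than $L$, and the levels $M(f^{1/p})$ are cofinal in $L'$. For large $M$, Lemma~\ref{lem:kappa}(1) gives
$$
\kappa\bigl(M(f^{1/p})\bigr)=\kappa(M)-\bigl(1-\tfrac1p\bigr)\deg\sW_M.
$$
Since $\lim\deg\sW_M\ge0$, we obtain $\kappa(L')\le\kappa(L)$. This contradicts maximality.
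\end{proof}

\section{Taylor expansions and algebraic leaves}\label{sec:leaves}

In this section, $L$ is a positive field of rank $r$, with $p$-basis $x$ and constant $c$. For every power $q$ of $p$ we have
$$
L\otimes_{L^q}L=L[t_1,\dots,t_r]/(t_1^q,\dots,t_r^q),\qquad t_i=1\otimes x_i-x_i\otimes1.
$$
The maps $g\mapsto1\otimes g$ are compatible as $q$ varies. They define the \emph{Taylor expansion}
$$
\tau:L\to L[[t_1,\dots,t_r]],\qquad \tau(x_i)=x_i+t_i,
$$
which we regard as a formal leaf through the generic point. Put $F=\bigcap_qL^q$.

\begin{lem}\label{lem:const}
The field $F$ is the perfect closure of $F\cap K$, and it is algebraically closed in $L$. The homomorphism $\tau$ is $F$-linear, and it takes $F$-independent elements to $L$-independent power series.
\end{lem}

\begin{proof}
The field $F$ is the largest perfect subfield of $L$. Each of its elements has a $p$-power in $K$, and algebraic extensions of perfect fields are perfect. This gives the first sentence. Linearity is clear.

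Let $g_1,\dots,g_b\in L$ be independent over $F$. Let $R_q\subseteq L^{\oplus b}$ be the $L$-span of their linear relations with coefficients in $L^q$. These spaces decrease, so they stabilise. The reduced echelon basis of the limit has entries in every $L^q$, and therefore consists of relations over $F$. Hence $R_q=0$ for large $q$. The elements $1\otimes g_i$ of $L\otimes_{L^q}L$ are then independent over $L$.
\end{proof}

To estimate degrees, we compare $\tau$ with expansions at a finite level.

\begin{construction}[Logarithmic diagonal]\label{con:diag}
Let $M\subseteq L$ be a level containing $x$, and let $S\subseteq X_M$ be a big open set on which $X_M$ and $D_M$ are smooth. Blow up $S\times S$ along $E\times E$, for every component $E$ of $D_M\cap S$, and remove the strict transforms of the divisors $E\times S$ and $S\times E$. Call the result $W_0$.

If $s$ is a local equation of $E$, this construction adjoins the unit $\pr_2^*s/\pr_1^*s$. Hence $\pr_1:W_0\to S$ is smooth and $\pr_1^*E=\pr_2^*E$. The diagonal lifts to a section with conormal bundle $\sE_M$.

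Complete $x$ to a $p$-basis $x_1,\dots,x_n$ of $M$. The functions $t_i=\pr_2^*x_i-\pr_1^*x_i$ are formal coordinates along the section, at the generic point of $S$. For $g\in M^q$ the difference $\pr_2^*g-\pr_1^*g$ vanishes to order $q$. It follows that
\begin{equation}\label{eq:compare}
\pr_2^*g\equiv\tau(g)\pmod{(t_1,\dots,t_n)^q}\qquad\text{for all }g\in M^q(x).
\end{equation}
The right hand side does not involve $t_{r+1},\dots,t_n$.
\end{construction}

\begin{notation}\label{not:Z}
Put $M_0=K(x)$ and $X_0=X_{M_0}$. Fix an embedding $X_0\subseteq\bP^N$ in which the generic point is $\eta=(1:\eta_1:\dots:\eta_N)$, with $\eta_i\in M_0$. Write $\sH=\sO(1)$ and $h=\deg\sH$. Let $Z_0\subseteq\bP^N_F$ be the smallest closed subscheme defined over $F$ that contains the point $\eta\in\bP^N(L)$. Its function field is $FM_0$. By Lemma~\ref{lem:const}, $Z_0$ is geometrically integral.
\end{notation}

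\begin{prop}[Algebraicity of the leaf]\label{prop:alg}
The variety $Z_0$ has dimension $r$.
\end{prop}

\begin{proof}
Applying $\tau$ shows that $x_1,\dots,x_r$ are algebraically independent over $F$. Thus $\dim Z_0\ge r$.

Let $\rho(a)$ be the Hilbert function of $Z_0$. By Lemma~\ref{lem:const}, $\rho(a)$ is the rank of the $L$-linear map
$$
H^0\bigl(\bP^N,\sO(a)\bigr)\otimes_kL\to L[[t_1,\dots,t_r]],\qquad
\Phi\mapsto\Phi\bigl(1,\tau(\eta_1),\dots,\tau(\eta_N)\bigr).
$$
Filter the source by the order of vanishing of the image. The filtration reaches the kernel at some order $\nu_0$. Choose $q>\nu_0$ and a level $M\subseteq L$ with $M_0\subseteq M^q(x)$.

Let $\sS$ be the trivial bundle on $S$ with fibre $H^0(\bP^N,\sO(a))$. A local section of $\sS$ gives a section of $\pr_2^*\sH^a$ on $W_0$. Let $\sS^\nu\subseteq\sS$ consist of those that vanish to order at least $\nu$ along the diagonal. Taking leading terms embeds $\sS^\nu/\sS^{\nu+1}$ into $\Sym^\nu\sE_M\otimes\sH^a$. By \eqref{eq:compare}, the two filtrations agree at the generic point for $\nu\le\nu_0$, and the leading terms lie in the subbundle $\Sym^\nu\sG_M\otimes\sH^a$.

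Let $\rho_\nu$ be the rank of $\sS^\nu/\sS^{\nu+1}$. A quotient of a trivial bundle has non-negative degree, so
$$
0\le\deg(\sS/\sS^{\nu_0})\le\sum_{\nu<\nu_0}\rho_\nu\,(ah-\nu c),
\qquad \sum_{\nu<\nu_0}\rho_\nu=\rho(a).
$$
The indices $\nu\le2ah/c$ therefore account for at least half of $\rho(a)$. As $\rho_\nu$ is at most the number of monomials of degree $\nu$ in $r$ variables, we get $\rho(a)\le2(2ah/c+1)^r$. Hence $\dim Z_0\le r$.
\end{proof}

\section{Proof of Theorem~\ref*{thm:main}}\label{sec:proof}

\subsection{Setup and overview}

By Proposition~\ref{prop:positive}, it suffices to prove the following statement.

\begin{thm}\label{thm:field}
If there is a positive field of rank $r$, then the conclusion of Theorem~\ref{thm:main} holds with $\dim Y=n-r$.
\end{thm}

We keep the notation of Section~\ref{sec:leaves}. Let $Y$ be a variety with function field $F\cap K$. By Lemma~\ref{lem:const} and Proposition~\ref{prop:alg}, it has dimension $n-r$. The geometric generic fibre $Z$ of $X\dashrightarrow Y$ is the image of $(Z_0)_{\overline F}$ under the finite map $X_0\to X$, and so it is irreducible. Let $U_0\subseteq X_0$ be the preimage of $U$. It remains to show that $(Z_0\cap U_0)_{\overline F}$ is multiply $\bA^1$-connected.

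In Step~1 we express the condition of lying in $U_0$ by affine equations. Step~2 produces polynomial solutions of these equations. In Step~3 we show that they pass through general points.

\subsection{Step 1: An affine model}

We use Jouanolou's device. Choose forms $g_1,\dots,g_s$ of a common degree $a$, none of them zero on $X_0$, whose common zero set in $X_0$ is $X_0\setminus U_0$. If a point $y$ of the cone over $X_0$ satisfies
\begin{equation}\label{eq:J}
\sum_bv_b\,g_b(y)=1
\end{equation}
for some $v$, then it defines a point of $U_0$.

On a big open subset of $X_0$, the $g_b$ generate a line bundle $\sL=\sH^a(-D')$, where $D'$ is supported on $D_{M_0}$. For a suitable effective divisor $G$, the line bundle $\sN=\sL^{-1}(G)$ has sections $v_b^0$ such that $\sum v_b^0g_b$ is the canonical section $1_G$ of $\sO(G)$. Let $\sV$ be the kernel of the surjection
$$
(g_b):\sN^{\oplus s}\to\sO(G).
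$$
Since $\alpha\ne0$, ample divisors have positive degree. Enlarging $G$, we may therefore assume that $\mu_{\min}(\sV)\ge0$ if $\sV\neq0$. Note that $h$ and $\deg\sN$ are non-negative.

Finally, fix forms over $F$ that generate the ideal of $Z_0$, and an integer $\Delta\ge a+1$ that bounds their degrees. All these choices are made once and for all.

\begin{construction}\label{con:W}
Given $e\ge1$, put $m=\Delta e$ and choose a power $q>m$ of $p$. Choose a level $M\subseteq L$ that contains $x$ and the coefficients of the equations of $Z_0$, and such that $M_0\subseteq M^q(x)$. Take $W_0\to S$ as in Construction~\ref{con:diag}.

Let $W_1\to W_0$ be the $\mathbb G_m$-torsor of isomorphisms $\pr_2^*\sH\to\pr_1^*\sH$. On $W_1$, the homogeneous coordinates of the second factor become sections $y_0,\dots,y_N$ of $\pr_1^*\sH$. Since $\pr_2^*D'=\pr_1^*D'$, the $g_b(y)$ generate $\pr_1^*\sL$. The equation $\sum v_bg_b(y)=1_G$ therefore defines an affine bundle
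$$
W\to W_1
$$
inside the total space of $\pr_1^*\sN^{\oplus s}$.

The morphism $W\to S$ is smooth. The diagonal, the identity of $\sH$ and $v^0$ define a section. Its conormal bundle $\sC$ has an increasing filtration with successive quotients
\begin{equation}\label{eq:four}
\sG_M,\qquad \sE_M/\sG_M,\qquad \sO_S,\qquad \sV^*.
\end{equation}
\end{construction}

At the generic point of $S$, trivialise $\sH$ by the zeroth homogeneous coordinate, and trivialise $\sL$ and $\sN$ accordingly. Then $y$ and $v$ become functions which satisfy \eqref{eq:J}. Formal coordinates for the four quotients \eqref{eq:four} are
$$
t_1,\dots,t_r;\qquad t_{r+1},\dots,t_n;\qquad y_0-1;\qquad v_2-v_2^0,\dots,v_s-v_s^0.
$$
By \eqref{eq:compare}, up to terms of order $q$ we have
\begin{equation}\label{eq:y}
y_i\equiv y_0\cdot\tau(\eta_i),
\end{equation}
and $v_1$ is determined by \eqref{eq:J}. The expansions of $y$ and $v$ to order $m$ therefore do not involve $t_{r+1},\dots,t_n$.

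\subsection{Step 2: From jets to affine lines}

Pull $W\to S$ back to a level $M'$ at which the four bundles \eqref{eq:four} have their Harder--Narasimhan filtrations. This level need not lie in $L$. We obtain a filtration of $\sC$ with semistable quotients. After a linear change within each of the four groups, our coordinates are adapted in the sense of Section~\ref{ssec:jets}. In the first group we have $\sigma_i\ge c$. In the third and fourth groups we have $\sigma_i\ge0$.

Apply Proposition~\ref{prop:cone} to the based $m$-jets and to the equations
$$
y_i^{(j)}:\sH^{-1}\to\sA_j,\qquad v_b^{(j)}:\sN^{-1}\to\sA_j,\qquad e<j\le m.
$$
For $\Sigma_0$ we may take all jet coordinates of the second group. We obtain a prime $\fp\subset A=M'[t_{ij}]$ and a set $\Sigma$ such that
\begin{equation}\label{eq:key}
\sum_{\substack{t_{ij}\notin\Sigma\\ i\le r}}\frac1j\ \le\ \frac{(N+1)h+s\deg\sN}{c}\,\log\Delta.
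\end{equation}
The right hand side does not depend on $e$.

Let $V=\Spec A/\fp$. Over $V$, the jets of $y$ and $v$ are given by polynomials $y(z)$ and $v(z)$ of degree at most $e$, with $y(0)=\eta$. They satisfy \eqref{eq:J} modulo $z^{m+1}$. By \eqref{eq:y} and the $F$-linearity of $\tau$, they also satisfy the equations of $Z_0$ modulo $z^{m+1}$. After substitution, all these equations have degree at most $\Delta e=m$ in $z$, so they hold identically.

Let $\Lambda$ be an algebraic closure of the function field of $V$. It contains $\Kp$, and hence $F$. We have constructed a morphism
$$
f:\bA^1_\Lambda\to(Z_0\cap U_0)_\Lambda,\qquad f(0)=\eta.
$$

\subsection{Step 3: End of proof}

The $x_i$ are rational functions on $X_0$. Put $\varphi=(x_1\circ f,\dots,x_r\circ f)$. This is a tuple of rational functions on $V\times\bA^1$ which is regular along $z=0$. Up to the linear change made in Step~2, its Taylor coefficients of orders $1,\dots,m$ are the $t_{ij}$ with $i\le r$.

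Let $\nu_j$ be the number of variables $t_{ij'}\notin\Sigma$ with $i\le r$ and $j'\le j$. Since $\Sigma$ is algebraically independent modulo $\fp$,
\begin{equation}\label{eq:trdeg}
\text{$\varphi\bmod z^{j+1}$ has transcendence degree at least $rj-\nu_j$ over $M'$, for $j\le m$.}
\end{equation}

\begin{lem}\label{lem:points}
Fix $\ell$, and let $z_1,\dots,z_\ell$ be indeterminates. If $e$ is large, then the $r\ell$ coordinates of $\varphi(z_1),\dots,\varphi(z_\ell)$ are algebraically independent over $M'(z_1,\dots,z_\ell)$.
\end{lem}

\begin{proof}
Suppose that they are dependent, and let $\lambda\geq 1$ be an integer with $\lambda\ell\le m$. Divide $\lambda\ell$ indeterminates $z_i$ into $\lambda$ groups of size $\ell$. The values $\varphi(z_i)$ then have transcendence degree at most $\lambda(r\ell-1)$ over $M'(z_1,\dots,z_{\lambda\ell})$.

Consider the rational map
$$
V\times\bA^{\lambda\ell}\dashrightarrow\bA^{r\lambda\ell}\times\bA^{\lambda\ell},\qquad
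\bigl(\varphi,(z_i)\bigr)\mapsto\Bigl(\varphi\bmod\prod_i(z-z_i),\ (z_i)\Bigr).
$$
Its source is irreducible. For distinct $z_i$, giving the remainder is equivalent to giving the values $\varphi(z_i)$. The general fibre therefore has dimension at least $\dim V-\lambda(r\ell-1)$. The map is regular along $V\times\{0\}$, and by semicontinuity the same bound holds for the fibres through the points of $V\times\{0\}$. Thus $\varphi\bmod z^{\lambda\ell}$ has transcendence degree at most $\lambda(r\ell-1)$. Comparing with \eqref{eq:trdeg}, we find
$$
\nu_{\lambda\ell-1}\ge\lambda-r.
$$

Order the variables $t_{ij}\notin\Sigma$ with $i\le r$ by weight. For $r<\lambda\le m/\ell$, the one in position $\lambda-r$ has weight less than $\lambda\ell$. The left hand side of \eqref{eq:key} is therefore at least
$$
\sum_{r<\lambda\le\Delta e/\ell}\frac1{\lambda\ell}.
$$
This sum tends to infinity with $e$, contradicting \eqref{eq:key}.
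\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:field} and \ref{thm:main}]
Given $\ell$, choose $e$ as in Lemma~\ref{lem:points}. Since $\Kp$ is algebraic over $M'$ and contains $F$, the point $\bigl(f(z_1),\dots,f(z_\ell)\bigr)$ has transcendence degree at least $r\ell$ over $F$. By Proposition~\ref{prop:alg}, it lies over the generic point of $Z_0^\ell$.

The coefficients of $y(z)$ and $v(z)$ generate an $\overline F$-subalgebra of $\Lambda$. Let $P$ be its spectrum. Then $f$ extends to a morphism $P\times\bA^1\to(Z_0\cap U_0)_{\overline F}$ whose $\ell$-fold evaluation map is dominant.
\end{proof}

\subsection{Proof of the corollaries}

\begin{proof}[Proof of Corollary~\ref{cor:tower}]
We use induction on $\dim X$. If $X$ already has the property required of $Y_b$, take $b=0$. Otherwise there is a normal projective variety $X'$, with $k(X')$ finite and purely inseparable over $k(X)$, such that $K_{X'}$ is not pseudo-effective. Theorem~\ref{thm:main}, with $U=X'$, gives a map $X'\dashrightarrow Y'$.

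Let $Y_1$ be a projective variety with function field $k(Y')^{\mathrm{perf}}\cap k(X)$. The fields $k(Y_1)$ and $k(Y')$ have the same perfect closure. Hence the geometric generic fibre of $X'\dashrightarrow Y'$ dominates that of $X\dashrightarrow Y_1$, which is therefore rationally connected. Since $\dim Y_1<\dim X$, the induction hypothesis applies to $Y_1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:surf}]
Choose a smooth projective compactification $X$ of $U$ with simple normal crossing boundary $D$. By the minimal model program and abundance for surfaces \cite{Tan14}, if $K_X+D$ were pseudo-effective it would have non-negative Kodaira dimension. Theorem~\ref{thm:main} therefore applies, and $Y$ is a point or a curve.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:pos}]
We may assume that $n\ge1$. Take $L=K$, which has rank $n$. If $L$ were not positive, Lemma~\ref{lem:step} would give a non-zero subbundle of $\sE_K$, defined over $K$, of non-negative degree. This is excluded by assumption. Theorem~\ref{thm:field} thus applies with $r=n$.
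\end{proof}

\end{document}
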